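\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Ds}{\triangle^s}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Fronts in nonlocal phase transitions]{Classification of fronts in nonlocal phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the fronts of the equation
$$u_t=\Ds u+f(u) \quad \mbox{in} \quad \R^n\times\R, \qquad s\in(1/2,1),$$
with $f$ an unbalanced bistable nonlinearity. In every dimension $n\ge2$ they are in one-to-one correspondence with the nonzero finite positive measures on the unit sphere.
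\end{abstract}

\maketitle

\section{Introduction}

This article classifies the entire solutions in which one stable phase invades the other for the equation
\be\label{eq}
u_t=\Ds u+f(u), \qquad (x,t)\in\R^n\times\R, \qquad n\ge 2,\quad s\in(1/2,1).
\ee
Here
$$\Ds u(x)=PV\int_{\R^n}(u(x+y)-u(x))K(y)\,dy, \qquad K(y)=c_{n,s}|y|^{-n-2s},$$
is normalized to have symbol $-|\xi|^{2s}$. The function $f\in C^\infty([0,1])$ vanishes at $0$ and $1$, and for some $u_*\in(0,1)$ it satisfies
$$f<0 \mbox{ in } (0,u_*), \quad f>0 \mbox{ in } (u_*,1), \quad f'(0)<0, \quad f'(1)<0, \quad \int_0^1f>0.$$
Thus $-f$ is the derivative of a double well potential with wells of different depths. The model is $f(u)=u(1-u)(u-u_*)$ with $u_*<1/2$.

We fix the level $\theta:=u_*/2$. By a theorem of Gui and Zhao \cite{GZ}, there are a unique speed $c$ and a unique increasing profile $g$ with
$$cg'=\Ds g+f(g), \qquad g(-\infty)=0, \quad g(0)=\theta, \quad g(+\infty)=1.$$
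Moreover $c>0$ and $0<g'(z)\le C(1+|z|)^{-1-2s}$. The solutions $g(ct-\xi\cdot x+z_0)$, $|\xi|=1$, are the planar fronts.

\begin{defn}\label{front}
A {\it front} is a solution $0<u<1$ of \eqref{eq} in $\R^n\times\R$ such that, for each small $\delta>0$, the set $\{u\ge\delta\}$ lies within bounded distance of the set $\{u\ge1-\delta\}$.
\end{defn}

The distance is taken in space-time. We assume no monotonicity and nothing on the shape of the level sets. All transition fronts in the sense of Berestycki and Hamel \cite{BH} are fronts.

Let $\mathcal M$ be the set of nonzero finite positive measures on $S^{n-1}$, with the weak topology. For $\mu\in\mathcal M$ put
$$Z_\mu(x,t):=\frac1\lambda\log\int_{S^{n-1}}e^{\lambda(ct-\xi\cdot x)}\,d\mu(\xi), \qquad \lambda:=\frac{c}{2D},$$
where $D>0$ is a constant, depending only on $s$ and $f$, which is defined in Lemma \ref{lin}. The spatial gradient $\nabla Z_\mu$ is independent of $t$, and $|\nabla Z_\mu|\le1$. Our main theorem is the following.

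\begin{thm}\label{TM}
For each $\mu\in\mathcal M$ there is exactly one front $u=u_\mu$ such that

1) $Z_\mu$ is bounded on $\{u=\theta\}$,

2) $\sup_t|u(x_k,t)-g(Z_\mu(x_k,t))|\to0$ whenever $|\nabla Z_\mu(x_k)|\to1$.

\noindent
Conversely, every front equals $u_\mu$ for exactly one $\mu\in\mathcal M$.

The bound in 1) depends only on $n$, $s$, $f$. The map $\mu\mapsto u_\mu$ is a homeomorphism for the locally uniform convergence of fronts, and $u_\mu\le u_{\tilde\mu}$ if and only if $\mu\le\tilde\mu$.
\end{thm}

The kernel $K$ has no exponential moments, so $\Ds$ cannot even be applied to the functions $e^{-\lambda\xi\cdot x}$. They enter through a local equation of second order, $\triangle\Psi=\lambda^2\Psi$, which governs the level sets at large scales. The constant $D$ is the effective diffusivity of the interface. It is built from an integral that converges only for $s>1/2$, and we make no claim for $s\le1/2$.

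For \eqref{eq}, nonplanar fronts were constructed by Chan and Wei \cite{CW}, who obtained pyramidal traveling waves in $\R^3$ for $s\in(1/2,1)$. For the classical Laplacian there are V-shaped, conical and pyramidal waves \cite{NT}, \cite{HMR}, \cite{T}, and fronts which change shape \cite{H}. In that setting, planar domain traveling fronts with Lipschitz level sets were classified in \cite{HMR}, and monotonicity in time and blowdowns were studied in \cite{GH}, \cite{W}. Guo and Wang \cite{GW} classified the fronts with finitely many facets and raised the problem of a general classification. Theorem \ref{TM} solves this problem for the fronts of the nonlocal equation.

The idea of describing entire solutions by measures goes back to Hamel and Nadirashvili \cite{HN} for the Fisher-KPP equation, see also \cite{GWZ}. Functions of the type $Z_\mu$ were used by Monneau, Roquejoffre and Roussier-Michon \cite{MRR} to construct traveling graphs for the forced mean curvature flow.

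A first consequence of Theorem \ref{TM} is the counterpart for moving interfaces of Savin's rigidity theorem for minimizers \cite{S}.

\begin{thm}\label{flat}
Let $u$ be a front. If one blowdown of $\{u=\theta\}\subset\R^{n+1}$ is a hyperplane, then $u$ is planar.
\end{thm}

We also obtain all traveling fronts and all transition fronts.

\begin{thm}\label{trav}
The front $u_\mu$ has the form $v(x-c'te_n)$, $c'>0$, if and only if $\mu$ is supported in $\{\xi_n=c/c'\}$. In particular, for each $c'>c$ there is, up to a time shift, exactly one such front which depends only on $|x'|$, $x_n$ and $t$. If $n=2$, every nonplanar front with this velocity is a translate of it.
\end{thm}

\begin{thm}\label{trans}
The transition fronts connecting $0$ and $1$ are exactly the $u_\mu$ for which $\supp\mu$ is contained in an open hemisphere.
\end{thm}

Our method comes from Savin's paper \cite{S}. We take from it three ideas. For $s>1/2$, bending the profile along a sphere of radius $R$ costs only $O(1/R)$. The long range interactions are controlled by two large balls which enclose the level set outside the flat cylinder. Flatness then improves by comparison with a linear local equation.

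Here the linear equation is the heat equation, reached through the Hopf-Cole transform as in the work of Matano and Nara \cite{MN} for $s=1$. We also use barriers of Fife-McLeod type \cite{FM}, a corrector in the spirit of Imbert and Souganidis \cite{IS}, and the sliding method as in \cite{BH}. A general front is not flat. However, it is flat near the points in the distant past which determine its present position. At these points the improvement of flatness gives an approximate mean value property for an exponential of the arrival time. The errors are summable, and this produces the measure $\mu$.

Section 2 contains notation and Section 3 the barriers. In Section 4 we study the geometry of $\{u=\theta\}$. The improvement of flatness is proved in Section 5, and the theorems above in Section 6.

\section{Notation and preliminaries}

We write $x=(x',x_n)$. Balls in $\R^n$ are denoted by $B_r$ and balls in space-time by $\mathcal B_r$. Constants which depend only on $n$, $s$, $f$ are called universal and are denoted by $C$, $C_i$, $c_i$. The letter $c$ is reserved for the speed.

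We extend $f$ smoothly to $\R$ with bounded derivatives, and fix $\kappa>0$ and $\delta_0\in(0,\theta/4)$ such that
$$f'\le-\kappa \quad\mbox{in}\quad (-\infty,4\delta_0]\cup[1-4\delta_0,\infty).$$
Let $\cN[V]:=V_t-\Ds V-f(V)$. We often use the moving coordinates $(x',z,t)$ with $z=ct-x_n$, in which $\p_t$ becomes $\p_t+c\,\p_z$.

We use freely some standard facts. The kernel $p_t$ of $e^{t\Ds}$ is positive and $\|\nabla p_t\|_{L^1}=Ct^{-1/(2s)}$ is integrable near $t=0$. By Duhamel's formula, solutions with values in $[0,1]$ have universal bounds on all derivatives one unit of time after the initial time. In particular, such entire solutions form a compact set. Interpolation with the bound for $g'$ gives
$$|g^{(k)}(z)|\le C_k(1+|z|)^{-2}, \qquad k\ge1.$$
If $w$ is bounded, $w(\cdot,t_0)\le0$, and $w_t-\Ds w\le Cw$ wherever $w>0$, then $w\le0$ for $t\ge t_0$. A bounded entire solution $w\ge0$ of $w_t-\Ds w=b(x,t)w$, with $b$ bounded, is either positive or identically zero.

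Since $2s>1$, the function $\min\{|y|,|y|^2\}K(y)$ is integrable. This gives
\be\label{comm}
|\Ds(bF)-b\,\Ds F|\le C\left(\|\nabla b\|_\infty+\|\nabla^2b\|_\infty\right)\|F\|_{C^1}.
\ee

\begin{lem}\label{damp}
Let $w$ be bounded in $\R^{n+1}$, and let $r\ge1$, $E\ge0$. If $w_t-\Ds w+\kappa w\le E$ in $\mathcal B_r(X)\cap\{w>0\}$, then
$$w(X)\le C\left(r^{-1}\|w\|_\infty+E\right).$$
\end{lem}

\begin{proof}
Take $0\le\chi\le1$ with $\chi(X)=0$, $\chi=1$ outside $\mathcal B_r(X)$ and $|\chi_t|+|\Ds\chi|\le C/r$. If $w(X)>0$, then $w-\|w\|_\infty\chi$ has a positive maximum in $\mathcal B_r(X)$. At that point $\kappa w(X)\le\kappa w\le Cr^{-1}\|w\|_\infty+E$.
\end{proof}

\section{Barriers}

We bend the profile $g$ first along spheres and then along graphs.

\begin{lem}[Radial barriers]\label{rad}
There are universal $R_0$, $C$ such that the following holds for $R\ge R_0$ and any entire solution $0\le u\le1$.

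a) If $u(\cdot,0)\le\delta_0$ in $B_{2R}$, then $u(\cdot,R/c-C)<\theta$ in $B_R$.

b) If $u(\cdot,0)\ge1-\delta_0$ in $B_R$, then $u(x,t)\ge1-\delta_0$ for $C\le t\le2R/c$ and $|x|\le R+ct-C$.
\end{lem}

\begin{proof}
Let $\varrho$ be smooth, with $\varrho=|x|$ outside $B_{R/2}$, $0\le\varrho\le R/2$ in $B_{R/2}$, $|\nabla\varrho|\le1$ and $|\nabla^2\varrho|\le C/R$. For a) put
$$Z=\varrho(x)-2R+ct+\beta(t), \qquad 0\le t\le R/c,$$
where $0\le\beta\le R/4$. We claim that
\be\label{res0}
|\cN[g(Z)]-\beta'g'(Z)|\le C_1/R.
\ee
If $|x|\le R/2$, then $|Z|\ge R/8$ in $B_{R/8}(x)$, and each of $cg'(Z)$, $f(g(Z))$, $\Ds[g(Z)]$ is $O(1/R)$ at $x$.

If $|x|\ge R/2$, then $p=\nabla Z(x)$ is a unit vector, and we must bound
$$\Ds[g(Z)]-(\Ds g)(Z)=\int\big[g(Z(x+y))-g(Z(x)+p\cdot y)\big]K(y)\,dy.$$
On the shell $r\le|y|\le2r$, the bracket is at most $g(Z+p\cdot y+w)-g(Z+p\cdot y-w)$ in absolute value, with $w=Cr^2/R$. Integrating first in the direction $p$, we see that the shell contributes at most $CR^{-1}r^{1-2s}\min\{1,r\}$. The sum over dyadic $r$ converges since $1/2<s<1$, and \eqref{res0} follows.

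Now let
$$V=g(Z)+a(t), \qquad a=\delta_0e^{-\kappa t}+\frac{C_1}{\kappa R}, \qquad \beta=\beta_0+C_2\int_0^ta.$$
Then $\beta\le C$ and $a\le2\delta_0$ for $R$ large. Where $g(Z)\notin[\delta_0,1-\delta_0]$ we have $\cN[V]\ge a'+\kappa a-C_1/R=0$. Elsewhere $g'(Z)$ is bounded below, and $\cN[V]\ge0$ if $C_2$ is large. If $\beta_0$ is large then $V\ge u$ at $t=0$. Hence $u\le V$, which gives a).

For b) use in the same way the subsolution $g(R+ct-\varrho-\beta)-a$ for $0\le t\le2R/c$.
\end{proof}

To follow a graph for a long time we need to cancel the curvature term. Let
$$\cL v:=cv_z-\Ds v-f'(g(z))v$$
be the linearized operator, and put
$$A(z):=\frac12\int_{\R^n}y_1^2\,g'(z+y_n)K(y)\,dy=C_s\int_\R g'(z+y)|y|^{1-2s}\,dy.$$
The constant $C_s>0$ does not depend on $n$, because integrating $K$ in one variable gives the kernel in one dimension less. The function $A$ is bounded with all its derivatives, and $A\ge\eps g'$ for some $\eps>0$.

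\begin{lem}\label{lin}
a) Every bounded solution of $v_t+\cL v=0$ in $\R^n\times\R$ is a constant multiple of $g'(z)$.

b) There is a unique constant $D$ for which $\cL\varphi=A-Dg'$ has a bounded solution $\varphi(z)$. All derivatives of $\varphi$ are bounded, and $D>0$.
\end{lem}

\begin{proof}
Let $\Sigma=\{|z|\le C\}$ be a strip outside which $f'(g)\le-\kappa$. By Lemma \ref{damp} with $r\to\infty$, a bounded entire subsolution which is nonpositive in $\Sigma$ is nonpositive everywhere.

a) If $w$ is a bounded solution and $\beta=\sup_\Sigma w/g'$, then $w\le\beta g'$ everywhere. By the strong maximum principle, a sequence of translates of $w$ in the variables $(x',t)$ converges to $\beta g'$.

Apply this to $w=v(\cdot+Y)-v$, with $Y$ a translation in $(x',t)$. The corresponding limit $v_\infty$ is bounded and $v_\infty(\cdot+Y)-v_\infty=\beta g'$, so $\beta=0$. Thus $v(\cdot+Y)\le v$ for all $Y$, and $v$ depends only on $z$. Taking now $w=v$ we find $v=\beta g'$.

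b) No bounded function $\varphi(z)$ satisfies $\cL\varphi>0$. Indeed, choose $\beta$ so that $\varphi+\beta g'$ has minimum $0$ on $\Sigma$. This is a global minimum, and there $\cL\varphi=\cL(\varphi+\beta g')\le0$.

Choose $W\in C_c^\infty(\R)$ with $W-f'(g)\ge\kappa$, and let $\cL_0=\cL+W$. The inverse of $c\,\p_z-\Ds+\Lambda$ is the convolution with a positive kernel of mass $1/\Lambda$ and with integrable derivative. For $\Lambda$ large, a contraction argument then shows that $\cL_0$ has a bounded inverse from $C_b(\R)$ to $C^1_b(\R)$. Hence $W\cL_0^{-1}$ is compact on $C_b(\R)$, and $\cL\cL_0^{-1}=I-W\cL_0^{-1}$ has index $0$. If $\cL\varphi$ is bounded with all derivatives, then so is $\varphi$, by iteration.

The kernel is one-dimensional by a), and $g'$ is not in the range by the first observation. This gives $\varphi$ and the uniqueness of $D$. If $D\le0$ then $\cL\varphi>0$, which is impossible.
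\end{proof}

From now on we fix
$$\alpha:=s-\tfrac12, \qquad q:=2/\alpha>4.$$

\begin{lem}[Graph approximations]\label{graph}
Let $\eta(x',t)$ solve
\be\label{HJ}
\eta_t=D\triangle\eta+\frac c2|\nabla\eta|^2 \qquad\mbox{in } \R^{n-1},
\ee
and assume that $N_j:=\|\nabla^j\eta(\cdot,t)\|_\infty\le1$ for $1\le j\le4$. Put $Z=z+\eta$ and
$$U:=g(Z)+\triangle\eta\,\varphi(Z)-\tfrac12|\nabla\eta|^2Zg'(Z).$$
Then
$$|\cN[U]|\le C\left(N_1^3+N_1N_2+N_2^2+N_2^{1-\alpha}N_3^\alpha+N_3+N_4\right).$$
\end{lem}

\begin{proof}
Denote the quantity in parentheses by $E$. Fix $x'$, and let $p=\nabla\eta(x')$ and $\omega(y')=\eta(x'+y')-\eta(x')-p\cdot y'$. Then
\begin{align*}
\Ds[g(Z)]&-(1+|p|^2)^s(\Ds g)(Z)\\
&=\int\big[g(Z+y_n+p\cdot y'+\omega)-g(Z+y_n+p\cdot y')\big]K(y)\,dy\\
&=\int_0^1\!\!\int\omega(y')\,g'(Z+y_n)\,K(y',y_n-p\cdot y'-\tau\omega)\,dy\,d\tau.
\end{align*}
Since $|p\cdot y'+\tau\omega|\le N_1|y'|$, the last kernel equals $K(y)(1+O(N_1))$. We also have
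$$|\omega|\le CN_2|y'|^2, \qquad |\omega-\tfrac12\nabla^2\eta(x')y'\cdot y'|\le CN_2^{1-\alpha}N_3^\alpha|y'|^{2+\alpha},$$
$$\int g'(Z+y_n)K(y)\,dy_n\le C|y'|^{-n-2s}\min\{1,|y'|\}.$$
The last function is integrable in $\R^{n-1}$ against $|y'|^\beta$ for $2s<\beta<1+2s$, in particular for $\beta=2$ and $\beta=2+\alpha$. Therefore
\be\label{res1}
\cN[g(Z)]=\eta_t\,g'-\triangle\eta\,A-s|\nabla\eta|^2\Ds g+O(E),
\ee
with the profiles evaluated at $Z$.

The other two terms of $U$ have the form $b(x',t)\phi(Z)$ with $\|\phi\|_{C^3}\le C$. The function
$$F(y)=\phi(Z+y_n+\eta(x'+y')-\eta(x'))-\phi(Z+y_n)$$
satisfies $|F|\le CN_1|y|$ in $\R^n$ and $|\nabla^2F|\le C(N_1+N_2)$ in $B_1$. Hence $\Ds[\phi(Z)]=(\Ds\phi)(Z)+O(N_1+N_2)$. By \eqref{comm}, each such term changes $\cN$ by
$$b\,(\cL\phi)(Z)+O\big(\|b_t\|_\infty+\|\nabla b\|_\infty+\|\nabla^2b\|_\infty+\|b\|_\infty(N_1+N_2)\big).$$
This includes the quadratic error coming from $f$. For $b=\triangle\eta$ and $b=|\nabla\eta|^2$ the error is $O(E)$, by \eqref{HJ}.

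Finally, differentiating the equation of $g(\tau z)$ at $\tau=1$ gives $\cL(zg')=cg'-2s\Ds g$. Together with \eqref{res1} and Lemma \ref{lin} this yields
$$\cN[U]=\left(\eta_t-D\triangle\eta-\tfrac c2|\nabla\eta|^2\right)g'+O(E)=O(E).\qedhere$$
\end{proof}

\section{Estimates for $\{u=\theta\}$}

In this section we show that the level set of a front is a Lipschitz graph over $\R^n$ with approximate supporting planes.

\begin{lem}\label{spread}
Let $u$ be a front, $0<c'<c$ and $\delta>0$. There is $M=M(u,c',\delta)$ such that
$$u(x,t)\ge\delta, \quad t'\ge t+M+|y-x|/c' \quad\Longrightarrow\quad u(y,t')\ge1-\delta.$$
In particular $u(x,t)$ tends to $0$ as $t\to-\infty$ and to $1$ as $t\to+\infty$.
\end{lem}

\begin{proof}
By compactness and the strong maximum principle, if $u$ is close enough to $1$ at a point, then $u\ge1-\delta_0$ in the ball of radius $R_0$ around it, at the same time. By Definition \ref{front} there is such a point within bounded distance of $(x,t)$. Take it as the origin.

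Lemma \ref{rad} b), applied with $R=2^kR_0$, $k\ge0$, gives $u(y,t')\ge1-\delta_0$ for $t'\ge C$ and $|y|\le ct'-C\log(2+t')$. Lemma \ref{damp} applied to $1-u$ proves the implication. If $u(x,t_k)\ge\delta$ along a sequence $t_k\to-\infty$, it would follow that $u\equiv1$.
\end{proof}

We write $u^\tau(x,t)=u(x,t+\tau)$.

\begin{lem}[Sliding]\label{slide}
Let $u$, $v$ be fronts.

a) If $u\ge v$ on the set $\{u\le1-\delta_0\}\cap\{v\ge\delta_0\}$, then $u\ge v$ everywhere.

b) Assume that $u^\tau\ge v$ for all large $\tau$, and let $[\tau^*,\infty)$ be the largest half-line on which this holds. Then, along a common sequence of translations, $u$ and $v$ converge to fronts $u_\infty$, $v_\infty$ with $u_\infty^{\tau^*}=v_\infty$.
\end{lem}

\begin{proof}
a) Where $v>u$, both values are below $\delta_0$ or both are above $1-\delta_0$. Apply Lemma \ref{damp} to $v-u$ and let $r\to\infty$.

b) By Lemma \ref{spread}, $\tau^*$ is finite. By a) there are $\tau_k\uparrow\tau^*$ and points $X_k$ at which $u^{\tau_k}<v$, $u^{\tau_k}\le1-\delta_0$ and $v\ge\delta_0$. Translate $X_k$ to the origin and pass to the limit. Then $u_\infty^{\tau^*}\ge v_\infty$, and at the origin both take the same value in $[\delta_0,1-\delta_0]$. So they coincide and take values in $(0,1)$. The condition of Definition \ref{front} passes to the limit.
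\end{proof}

\begin{prop}\label{mono}
An entire solution $0\le u\le1$ is a front if and only if $u_t\ge c|\nabla u|$ and $u$ takes a value in $(0,u_*)$. In this case $u_t>0$, the level set $\{u=\theta\}$ is a graph $\{t=h(x)\}$ with $c|h(x)-h(y)|\le|x-y|$, and
\be\label{tail}
|u-1_{\{t>h(x)\}}|\le\frac C{1+|t-h(x)|}
\ee
with $C$ universal. The fronts with $h(0)=0$ form a compact set.
\end{prop}

\begin{proof}
Let $u$ be a front and $y\in\R^n$. By Lemmas \ref{spread} and \ref{slide} a), we have $u(x+y,t+\tau)\ge u(x,t)$ for $\tau$ large. Lemma \ref{slide} b) gives a front $u_\infty$ which is invariant under the translation $(y,\tau^*)$. By Lemma \ref{spread} this is impossible if $\tau^*>|y|/c$. Hence $u_t\ge c|\nabla u|$.

Conversely, let $\mathcal S$ be the compact set of entire solutions $0\le u\le1$ with $u_t\ge c|\nabla u|$. The limits of $u\in\mathcal S$ as $t\to\pm\infty$ are constants, and so they are zeros of $f$. Suppose that $u(0,0)=\delta\in(0,u_*)$. Then the limit at $-\infty$ is $0$. If the limit at $+\infty$ were $u_*$, we would have $u_t\le\Ds u$, and
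$$\delta\le\int p_T(y)u(y,-T)\,dy\le u(0,-T/2)+\int_{|y|\ge cT/2}p_T(y)\,dy.$$
The right hand side tends to $0$ as $T\to\infty$, since $T^{1/(2s)}\ll T$. So the limit at $+\infty$ is $1$.

By compactness and monotonicity, $u(0,M_\delta)\ge1-\delta$ with $M_\delta$ independent of $u$. Hence, if $u\in\mathcal S$ takes a value in $(0,u_*)$, then $u(x,t)\ge\delta$ implies $u(x,t+M_\delta)\ge1-\delta$, and $u$ is a front. The strong maximum principle gives $u_t>0$. Estimate \eqref{tail} follows from the case $\delta=\delta_0$ and Lemma \ref{damp}. The other statements are now clear.
\end{proof}

\begin{lem}[Supporting planes]\label{supp}
Let $u$ be a front. For each $p\in\R^n$ there is a unit vector $\nu(p)$ such that
\be\label{S}
ch(p+y)\le ch(p)+\nu(p)\cdot y+C_*\log^2(2+|y|) \qquad \forall\, y\in\R^n,
\ee
with $C_*$ universal.
\end{lem}

\begin{proof}
By \eqref{tail} and Lemma \ref{rad} a), for any two concentric balls
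$$\min_{\overline B_{2R}}ch\le\min_{\overline B_R}ch-R+C.$$
(For $R\le R_0$ this is trivial.) Summing over dyadic radii, we find points $p_0=p,p_1,p_2,\dots$ with
$$|p_{k+1}-p_k|\le2^k, \qquad ch(p_{k+1})\le ch(p_k)-2^k+C(k+1).$$
Thus for $k\ge1$
$$2^k-Ck^2\le ch(p)-ch(p_k)\le|p-p_k|\le2^k.$$
The vectors $p-p_k$ and $p_k-p_{k+1}$ have lengths $2^k+O(k^2)$, and their sum has length $2^{k+1}+O(k^2)$. So for large $k$ the angle between them is at most $Ck2^{-k/2}$. Hence the directions $\nu_k$ of $p-p_k$ converge to a unit vector $\nu$, and $|\nu_k-\nu|\le Ck2^{-k/2}$. For $k\ge C$ we obtain
$$ch(p+y)\le ch(p_k)+|p-p_k+y|\le ch(p)+Ck^2+\nu_k\cdot y+C2^{-k}|y|^2.$$
We conclude by taking $2^k$ comparable to $(2+|y|)^2$.
\end{proof}

\begin{defn}\label{dflat}
Fix a direction, which we take to be $e_n$, and let $C_0=4C_*+3$. A point $x$ is {\it $R$-flat} if
$$ch(x+re_n)-ch(x-re_n)\ge2r-C_0\log^2(2+r) \qquad\mbox{for } 0\le r\le R.$$
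It has {\it property $P(\delta)$} if
$$|u(x+y,h(x)+t)-g(ct-y_n)|\le\delta \qquad\mbox{for } |y|\le\delta^{-q},\ |t|\le\delta^{-q}.$$
\end{defn}

Near a flat point the interface is trapped between two large balls. Indeed, the Lipschitz bound between $x+y$ and the points $x\pm re_n$ gives, for $0<r\le R$,
\be\label{trap}
|ch(x+y)-ch(x)-y_n|\le C_0\log^2(2+r)+|y'|^2/r \qquad\mbox{if } |y_n|\le r/2.
\ee

\begin{lem}\label{start}
For each $\delta>0$ there is $r_0(\delta)$ such that, if all points of $B_{r_0}(x)$ are $r_0$-flat, then $x$ has property $P(\delta)$.
\end{lem}

\begin{proof}
By compactness it suffices to show that a front is planar in the direction $e_n$ if all its points are $R$-flat for every $R$. In this case \eqref{trap}, with $r=(2+|y|)^2$, gives
$$|ch(x+y)-ch(x)-y_n|\le C\log^2(2+|y|) \qquad \forall\,x,y.$$
The same holds for limits of translates of $u$. Apply Lemma \ref{slide} b) to $u(\cdot+y,\cdot)$ and $u$. The limit satisfies $h_\infty(ky)=h_\infty(0)+k\tau^*$ for all integers $k$, so $c\tau^*=y_n$. Thus $u(x+y,t+y_n/c)\ge u(x,t)$ for all $y$. Hence $u$ is an increasing function of $ct-x_n$, and so it is a translate of $g$.
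\end{proof}

\section{Improvement of flatness}

Given a front, we define
$$\psi:=e^{-\lambda ch}, \qquad \mathcal P_T:=e^{DT(\triangle-\lambda^2)}.$$
Since $c=2D\lambda$, we have
\be\label{PT}
\frac{\mathcal P_T\psi(x)}{\psi(x)}=(4\pi DT)^{-n/2}\int\exp\left(-\frac{(|y-x|-cT)^2}{4DT}-\lambda\,d(x,y)\right)dy,
\ee
where
$$d(x,y):=|x-y|-ch(x)+ch(y)\ge0.$$
For planar fronts $\mathcal P_T\psi=\psi$.

\begin{thm}[Improvement of flatness]\label{IF}
There is a universal $\delta_1>0$ with the following property. Let $u$ be a front with $h(0)=0$, and let
$$\delta\le\delta_1, \qquad \delta^{-4q}\le T\le\delta^{-100q}, \qquad L:=|\log\delta|, \qquad \rho:=L^2\sqrt T.$$
Assume that $0$ is $\rho^2$-flat, and that $P(\delta)$ holds at all points of the cylinder $\{|x'|\le3\rho,\ |x_n|\le2cT\}$. Then

1) $P(\delta/2)$ holds at $0$,

2) $|\mathcal P_T\psi(0)-1|\le C\delta$.
\end{thm}

We write $\ell:=\delta^{-q}$. First we gain a small factor at bounded scales.

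\begin{lem}\label{osc}
Let $\sigma>0$. If $h(0)=0$, $P(\delta)$ holds at $0$, and $\delta$ is small depending on $\sigma$, then
$$|u(x,0)-g(-x_n)|\le\sigma\delta \qquad\mbox{for } |x'|\le1/\sigma,\quad |x_n|\le\ell/4.$$
\end{lem}

\begin{proof}
Let $v=\chi\,(u-g(z))/\delta$, where $\chi$ is a cutoff at scale $\ell$, equal to $1$ for $|x|,|t|\le\ell/2$ and supported in $|x|,|t|\le\ell$. Then $|v|\le1$ and $v(0,0)=0$. By \eqref{comm},
$$v_t+\cL v=O(\delta+\delta^{-1}\ell^{-1})=O(\delta) \qquad\mbox{in } \R^{n+1}.$$
By Duhamel's formula these functions are equicontinuous. By Lemma \ref{lin} a), they tend to $0$ locally uniformly as $\delta\to0$. For large $|z|$, Lemma \ref{damp} gives $|v|\le C/|z|+C\delta$. The two facts imply the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IF}]
Let $\sigma\in(0,1)$ be small, to be fixed in Step 4. The constants below do not depend on $\sigma$, and $\delta$ is small depending on $\sigma$. Fix an initial time $t_0$ with $|t_0+T|\le\rho$. We work for $t\in[t_0,T]$ and put $\tau=t-t_0\le3T$.

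By \eqref{trap},
\be\label{coarse}
|ch(x)-x_n|\le C_1L^2+|x'|^2/\rho^2 \qquad\mbox{if } |x_n|\le\rho^2/2.
\ee
This applies whenever $|z|\le\rho^2/4$. With \eqref{tail} we get
\be\label{far}
|u-1_{\{z>0\}}|\le C\delta^2 \qquad\mbox{if } \delta^{-2}(1+|x'|^2/\rho^2)\le|z|\le\rho^2/4.
\ee

\smallskip
{\it Step 1: The initial graph.} By \eqref{coarse} there is a measurable function $\tilde\eta$ on $\{|x'|\le3\rho\}$ with
$$h(x',ct_0+\tilde\eta(x'))=t_0, \qquad |\tilde\eta|\le M:=2C_1L^2.$$
We use $P(\delta)$ and Lemma \ref{osc} at these points. Since $g'(0)>0$, we find
$$|\tilde\eta(x')-\tilde\eta(y')|\le\begin{cases}C\delta&\mbox{if }|x'-y'|\le\ell/2,\\ C\sigma\delta&\mbox{if }|x'-y'|\le1/\sigma.\end{cases}$$
Let $\eta_0$ be the mollification of $\tilde\eta$ at scale $1/\sigma$, so that $|\eta_0-\tilde\eta|\le C\sigma\delta$. Lemma \ref{osc} for $|z|\le\ell/8$ and \eqref{far} for $|z|\ge\ell/8$ give
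\be\label{init}
|u(\cdot,t_0)-g(z+\eta_0)|\le C\sigma\delta \qquad\mbox{if } |x'|\le2\rho,\quad |z|\le\rho^2/4.
\ee
Let $\chi(x')$ be a cutoff at scale $\rho$, equal to $1$ for $|x'|\le\rho/4$ and to $0$ for $|x'|\ge\rho/2$. Put
$$\eta_0^\pm:=\chi\eta_0\pm(1-\chi)M.$$
Since $M/\rho\le C\ell^{-2}$, we have in all of $\R^{n-1}$, for $1\le j\le4$,
\be\label{data}
|\eta_0^\pm|\le M, \qquad |\nabla^j\eta_0^\pm|\le C\delta\sigma^j, \qquad |\eta_0^\pm(x')-\eta_0^\pm(y')|\le C\delta\left(1+\frac{|x'-y'|}\ell\right).
\ee

\smallskip
{\it Step 2: The evolution of the graph.} Let $G_\tau$ be the kernel of $e^{D\tau\triangle}$ in $\R^{n-1}$. The functions
$$\eta^\pm:=\lambda^{-1}\log\Phi^\pm, \qquad \Phi^\pm:=G_\tau*e^{\lambda\eta_0^\pm},$$
solve \eqref{HJ}, and $|\eta^\pm|\le M$. The mass of $G_\tau$ outside $\{|x'|\le\rho/8\}$ is at most $e^{-c_1L^4}$, while $e^{\lambda M}\le e^{CL^2}$. Hence
\be\label{sides}
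|\eta^+-\eta^-|\le\delta^2 \ \mbox{ if } |x'|\le\rho/8, \qquad\quad |\eta^\pm\mp M|\le\delta^2 \ \mbox{ if } |x'|\ge\rho.
\ee
We claim that for $1\le j\le4$
\be\label{der}
\|\nabla^j\eta^\pm\|_\infty\le\begin{cases}C\delta(\sigma^{-2}+\tau)^{-j/2}&\mbox{if }\tau\le\ell^2,\\ CL^{2j}\tau^{-j/2}&\mbox{if }\tau\ge\ell^2.\end{cases}
\ee
It suffices to prove these bounds for $|\nabla^j\Phi|/\Phi$, where $\Phi=\Phi^\pm$ has initial value $\Phi_0$. The inequality $|\nabla^j\Phi|\le C\delta\sigma^j\Phi$ holds initially and is preserved by convolution. For $\tau\le\ell^2$ we write
$$\nabla^j\Phi(x')=\int\nabla^jG_\tau(y')\big(\Phi_0(x'-y')-\Phi_0(x')\big)\,dy'.$$
The last bound in \eqref{data} gives $|\nabla^j\Phi|\le C\delta\tau^{-j/2}\Phi_0$, and likewise $\Phi=(1+O(\delta))\Phi_0$. For $\tau\ge\ell^2$ we use that $|\nabla^jG_\tau|\le CL^{2j}\tau^{-j/2}G_\tau$ when $|y'|\le L^2\sqrt\tau$. The remaining $y'$ contribute at most $\tau^{-j/2}e^{CL^2-c_1L^4}\Phi$. This proves \eqref{der}.

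Let $U^\pm$ be the functions associated to $\eta^\pm$ in Lemma \ref{graph}. By \eqref{der},
$$|U^\pm-g(z+\eta^\pm)|+|U^\pm_z-g'(z+\eta^\pm)|\le C\sigma\delta,$$
$$|\cN[U^\pm]|\le E(\tau):=C\delta(\sigma^{-2}+\tau)^{-1-\alpha/2}+CL^8(\ell^2+\tau)^{-1-\alpha/2}.$$
Since $\ell^{-\alpha}=\delta^2$, we have
\be\label{intE}
\int_0^\infty E\,d\tau\le C\sigma^\alpha\delta.
\ee

\smallskip
{\it Step 3: Comparison.} In the variables $(x',z)$ consider the sets
$$\mathcal C:=\{|x'|\le\rho,\ |z|\le\rho\},$$
$$\mathcal F:=\{|x'|\ge2\rho,\ |z|\le\delta^{-2}(1+|x'|^2/\rho^2)\}\cup\{|z|\ge\rho^2/4\}.$$
We have no control on $u-U^\pm$ in $\mathcal F$, but this set has little influence on $\mathcal C$. The function $\omega(x)=(1+|x|^2/b^2)^{-(n+2s)/2}$ satisfies $|\nabla\omega|\le Cb^{-1}\omega$ and $|\Ds\omega|\le Cb^{-2s}\omega$, see \cite{BV}. Fix $b$ large, and let $m$ be a large multiple of the convolution of $\omega$ with the indicator of the $1$-neighborhood of $\mathcal F$. Then $m\ge0$ is bounded, and
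$$m\ge2 \ \mbox{ in } \mathcal F, \qquad |cm_z-\Ds m|\le\kappa m \ \mbox{ in } \R^n.$$
In $\mathcal C$ we have
$$m\le C\int_{|y'|\ge\rho}\frac{|y'|^2}{\delta^2\rho^2}\,|y'|^{-n-2s}\,dy'+C\rho^{-4s}\le m_0:=C\delta^{-2}\rho^{-1-2s}.$$
Notice that $Tm_0\le C\delta^{-2}T^{-\alpha}\le C\delta^6$.

Define $a(t)$, $\beta(t)$ by
$$a'+\frac\kappa2a=E+(\kappa+\|f'\|_\infty)m_0, \quad a(t_0)=C_2\sigma\delta, \qquad \beta'=C_3a, \quad \beta(t_0)=0.$$
By \eqref{intE}, we have $0\le a,\beta\le C\sigma^\alpha\delta$ on $[t_0,T]$. Let
$$U:=U^+(x',z+\beta,t), \qquad V:=U+a+m.$$
We claim that $u\le V$.

At $t=t_0$ this holds if $C_2$ is large. Indeed, in $\mathcal F$ we have $V\ge1$. Outside $\mathcal F$ we use \eqref{init} and $\eta_0^+\ge\eta_0$ when $|x'|\le2\rho$, and \eqref{far} when $|x'|\ge2\rho$.

It remains to check that $\cN[V]\ge0$ at any point where $u>V$. Such a point is not in $\mathcal F$, and
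$$\cN[V]\ge-E+C_3a\,U_z+a'-\kappa m-\big(f(V)-f(U)\big).$$
If $V\le4\delta_0$ or $U\ge1-4\delta_0$, then $f(V)-f(U)\le-\kappa(a+m)$. Since $U_z\ge-C\delta$, we get $\cN[V]\ge0$.

Otherwise $u>4\delta_0$ and $U<1-4\delta_0$. By \eqref{tail} and \eqref{coarse},
$$-C-C_1L^2-|x'|^2/\rho^2\le z\le C-\eta^+.$$
If $|x'|\ge2\rho$, these bounds place the point in $\mathcal F$, which is excluded. If $\rho\le|x'|\le2\rho$, they contradict \eqref{sides}, because $M=2C_1L^2$. So the point is in $\mathcal C$, and there $m\le m_0$. It follows that $g(z+\beta+\eta^+)\in[\delta_0,1-\delta_0]$, and hence $U_z\ge c_2>0$. Therefore
$$\cN[V]\ge\left(C_3c_2-\kappa/2-\|f'\|_\infty\right)a\ge0$$
for $C_3$ large, and the claim is proved.

The symmetric argument gives $u\ge U^-(x',z-\beta,t)-a-m$. By \eqref{sides} we conclude that
\be\label{close}
|u-g(z+\eta^+)|\le C\sigma^\alpha\delta \qquad\mbox{if } |x'|\le\rho/8,\quad |z|\le\rho,\quad t_0\le t\le T.
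\ee

\smallskip
{\it Step 4: Conclusion.} Since $u(0,0)=g(0)$, \eqref{close} gives $|\eta^+(0,0)|\le C\sigma^\alpha\delta$. In the region $|x|,|t|\le(\delta/2)^{-q}$ we have $\tau\ge T/2$. By \eqref{der} and \eqref{HJ}, the oscillation of $\eta^+$ there is at most $CL^2\ell\,T^{-1/2}\le\delta^2$. Hence $|u-g(z)|\le C\sigma^\alpha\delta$ in this region. We fix $\sigma$ so that $C\sigma^\alpha\le1/2$, and 1) follows.

For 2), property $P(\delta)$ at $(y',ct_0+\tilde\eta(y'))$ shows that
$$y_n-ch(y)=\tilde\eta(y')+O(\delta) \qquad\mbox{at } y=(y',ct_0).$$
Also $G_{|t_0|}=(1+O(\delta))G_T$ for $|y'|\le\rho$. Thus the relation $\Phi^+(0,0)=1+O(\delta)$ becomes
\be\label{slice}
\int_{|y'|\le\rho/4}G_T(y')\,e^{\lambda(y_n-ch(y))}\,dy'=1+O(\delta).
\ee
Since $t_0$ was arbitrary, this holds whenever $|y_n+cT|\le c\rho$. On the other hand,
$$\mathcal P_T\psi(0)=\int(4\pi DT)^{-1/2}e^{-\frac{(y_n+cT)^2}{4DT}}\,G_T(y')\,e^{\lambda(y_n-ch(y))}\,dy.$$
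The part of this integral outside $\{|y'|\le\rho/4,\ |y_n+cT|\le c\rho\}$ is at most $e^{CL^2-c_1L^4}\le\delta$. For this we use \eqref{coarse} when $|y_n|\le\rho^2/2$, and \eqref{PT} otherwise. Integrating \eqref{slice} in $y_n$ we obtain 2).
\end{proof}

Let $\delta_k:=2^{1-k}\delta_1$ and $r_k:=r_0(\delta_1)+\delta_k^{-5q}$ for $k\ge1$.

\begin{cor}\label{iter}
If all points of $B_{r_k}(x)$ are $r_k$-flat, then $P(\delta_k)$ holds at $x$.
\end{cor}

\begin{proof}
For $k=1$ this is Lemma \ref{start}. To pass from $k$ to $k+1$, apply Theorem \ref{IF} at $x$ with $\delta=\delta_k$ and $T=\delta_k^{-4q}$. If $\delta_1$ is small, then $\rho^2$ and the diameter of the cylinder are less than $\delta_k^{-5q}\le r_{k+1}-r_k$. So the induction hypothesis applies at every point of the cylinder.
\end{proof}

\section{The measure of a front}

The integral \eqref{PT} is carried by the points $y$ for which $d(x,y)$ is small. We show that Theorem \ref{IF} applies at these points. Let $\gamma:=1/(200q)$.

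\begin{lem}\label{mv}
Let $u$ be a front and $T\ge C$. Assume that
\be\label{good}
cT/2\le|x-y|\le2cT, \qquad d(x,y)\le T^\gamma.
\ee
Then
$$|\mathcal P_S\psi(y)-\psi(y)|\le CT^{-4\gamma}\psi(y) \qquad\mbox{for } T^{1-2\gamma}\le S\le3T^{1-2\gamma}.$$
\end{lem}

\begin{proof}
We may assume $y=0$, $h(0)=0$ and $x=Re_n$, so that $ch(x)\ge R-T^\gamma$. Put $\eps(p)=|\nu(p)-e_n|$. Then $\nu_n(p)=1-\eps(p)^2/2$ and $|\nu'(p)|\le\eps(p)$. Estimate \eqref{S} from $0$ to $x$ gives $\eps(0)^2\le CT^{\gamma-1}$.

Let $|p'|\le\sqrt T$ and $|p_n|\le R/2$. Estimate \eqref{S} from $0$ to $p$ gives $ch(p)\le p_n+CT^\gamma$. Using it once more, from $p$ to $x$, we find
$$R\le p_n+(R-p_n)\left(1-\tfrac12\eps(p)^2\right)+\eps(p)\sqrt T+CT^\gamma.$$
Hence $\eps(p)^2\le CT^{\gamma-1}$.

If moreover $|p_n|\le R/4$ and $r\le T^{1-3\gamma/2}$, then \eqref{S} from $p+re_n$ to $p-re_n$ gives
$$ch(p+re_n)-ch(p-re_n)\ge2r-1-C_*\log^2(2+2r).$$
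So all points of $\{|p'|\le\sqrt T,\ |p_n|\le R/4\}$ are $T^{1-3\gamma/2}$-flat.

Choose $k$ with $T^{-4\gamma}\le\delta_k\le2T^{-4\gamma}$. Then $r_k\le C+T^{1/10}$. By Corollary \ref{iter}, $P(\delta_k)$ holds in $\{|p'|\le\sqrt T/2,\ |p_n|\le R/8\}$. For $T$ large, the hypotheses of Theorem \ref{IF} are satisfied with $\delta=\delta_k$ and with $S$ in place of $T$. Its part 2) is the desired estimate.
\end{proof}

\begin{prop}\label{lim}
For every front the limit $\Psi:=\lim_{T\to\infty}\mathcal P_T\psi$ exists and solves $\triangle\Psi=\lambda^2\Psi$. Moreover, with $C$ universal,
\be\label{rate}
C^{-1}\psi\le\Psi\le C\psi, \qquad\quad |\mathcal P_T\psi-\Psi|\le CT^{-2\gamma}\Psi \quad\mbox{for } T\ge C.
\ee
\end{prop}

\begin{proof}
Fix $x$ and let $I(T)=\mathcal P_T\psi(x)/\psi(x)$. By \eqref{S}, we have $d(x,y)\le C\log^2T$ in the unit ball around $x-cT\nu(x)$. So \eqref{PT} gives $I(T)\ge e^{-C\log^2T}$ for $T$ large. It also gives $\mathcal P_S\psi\le C(1+S)^n\psi$ everywhere. The points $y$ which violate \eqref{good} contribute at most $CT^ne^{-\lambda T^\gamma}$ to \eqref{PT}.

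We write $\mathcal P_{T+S}=\mathcal P_T\mathcal P_S$ and use Lemma \ref{mv} at the other points. This gives
$$I(T+S)=\big(1+O(T^{-4\gamma})\big)I(T) \qquad\mbox{for } T^{1-2\gamma}\le S\le3T^{1-2\gamma}.$$
Let $T_0$ be large and $T_{j+1}=T_j+T_j^{1-2\gamma}$. Then $\sum_{i\ge j}T_i^{-4\gamma}\le CT_j^{-2\gamma}$. Every $T\in[T_{j+1},T_{j+2}]$ is reached from $T_j$ by one admissible step. Finally $C^{-1}\le I(T_0)\le C$. This proves the convergence and \eqref{rate}.

By \eqref{rate} we have $\mathcal P_S\Psi=\Psi$ for all $S>0$, and the equation follows.
\end{proof}

Every nonnegative solution of $\triangle\Psi=\lambda^2\Psi$ in $\R^n$ has the form
$$\Psi(x)=\int_{S^{n-1}}e^{-\lambda\xi\cdot x}\,d\mu(\xi)$$
for a unique finite measure $\mu\ge0$, see \cite{CL}. So Proposition \ref{lim} assigns to each front $u$ a measure $\mu(u)\in\mathcal M$. The assignment commutes with orthogonal transformations, and the planar front $g(ct-\xi\cdot x)$ corresponds to the unit mass at $\xi$. Also
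\be\label{cov}
\mu\big(u(\cdot+x_0,\cdot+t_0)\big)=e^{\lambda(ct_0-\xi\cdot x_0)}\mu(u).
\ee

\begin{proof}[Proof of Theorem \ref{TM}]
We show that $u\mapsto\mu(u)$ is a bijection whose inverse has the stated properties.

\smallskip
{\it Claim 1: The map is continuous. If $\mu(u_k)\to\mu\in\mathcal M$, then a subsequence of $u_k$ converges to a front with measure $\mu$.}

If $u_k\to u$, then $h_k\to h$ and $\mathcal P_T\psi_k\to\mathcal P_T\psi$ for each $T$. Since \eqref{rate} is uniform, $\Psi_k\to\Psi$ pointwise, and so $\mu(u_k)\to\mu(u)$. If $\mu(u_k)\to\mu\ne0$, then $\Psi_k(0)$ has a positive limit. By \eqref{rate} the sequence $h_k(0)$ is bounded, and we use the compactness in Proposition \ref{mono}.

\smallskip
{\it Claim 2: $u\ge v$ if and only if $\mu(u)\ge\mu(v)$. In particular the map is injective.}

If $u\ge v$, then $\Psi_u-\Psi_v$ is a nonnegative solution, and so $\mu(u)\ge\mu(v)$.

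Conversely, $\mu(u)\ge\mu(v)$ implies $h_u\le h_v+C$. By \eqref{tail} and Lemma \ref{slide} a), we have $u^\tau\ge v$ for $\tau$ large. Let $\tau^*$, $u_\infty$, $v_\infty$ be given by Lemma \ref{slide} b). Then \eqref{cov} and Claim 1 give
$$\mu(u_\infty)\ge\mu(v_\infty)=e^{\lambda c\tau^*}\mu(u_\infty).$$
Hence $\tau^*\le0$ and $u\ge v$.

\smallskip
{\it Claim 3: The map is onto.}

By Claim 1 its image is closed in $\mathcal M$. So it suffices to approximate a measure $\mu$ which consists of masses $m_i>0$ at distinct points $\xi_1,\dots,\xi_k$. Fix $r$ large, and define $X_i=(x_i,t_i)$ by
$$x_i=-r\xi_i, \qquad e^{-\lambda ct_i}=m_ie^{\lambda r}.$$
For $j$ large and $b\in[0,B]^k$, let $u_b$ be the solution for $t\ge-j$ which at $t=-j$ coincides with the subsolution
$$\max_i\,g(ct-\xi_i\cdot x+\log b_i), \qquad g(-\infty):=0.$$
We take $B$ so large that $u_b(X_i)>\theta$ when $b_i=B$. Compose the continuous map $b\mapsto(b_i+\theta-u_b(X_i))_i$ with the projection onto $[0,B]^k$. By Brouwer's theorem there is a fixed point $b$, and it satisfies
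\be\label{fix}
u_b(X_i)\ge\theta \ \mbox{ for all } i, \qquad u_b(X_i)=\theta \ \mbox{ for } i\in J:=\{i:\ b_i>0\}.
\ee
The set $J$ is not empty, since otherwise $u_b\equiv0$. By comparison at time $-j$,
\be\label{cone}
u_b(x+y,t+\tau)\ge u_b(x,t) \qquad\mbox{if } \tau\ge0 \ \mbox{ and } \ c\tau\ge\max_{i\in J}\xi_i\cdot y.
\ee

Let $j\to\infty$ along a subsequence on which $J$ is constant. We obtain an entire solution $u_r$ which satisfies \eqref{fix} and \eqref{cone}. It is a front by Proposition \ref{mono}. By Claim 2 and \eqref{cov}, we have $c\tau\ge\xi\cdot y$ on $\supp\mu(u_r)$ for all $(y,\tau)$ as in \eqref{cone}. Taking $y=\xi$, we see that $\mu(u_r)$ is supported in $\{\xi_i:\ i\in J\}$.

Let $m_i^r$ be the mass of $\mu(u_r)$ at $\xi_i$. By \eqref{fix}, $\psi(x_i)\ge m_ie^{\lambda r}$, with equality for $i\in J$. Thus \eqref{rate} gives $m_i^r\le Cm_i$ for all $i$. Consequently, as $r\to\infty$,
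$$m_i^r+o(1)=e^{-\lambda r}\Psi(x_i)\ge m_i/C.$$
So for $r$ large $J$ contains all the indices.

Along a subsequence $m_i^r\to m_i^*>0$. By \eqref{cov}, the measure of $u_r(\cdot+X_i)$ tends to the mass $m_i^*/m_i$ at $\xi_i$. By Claims 1 and 2, these fronts converge to $g(ct-\xi_i\cdot x+\lambda^{-1}\log(m_i^*/m_i))$. They equal $\theta$ at the origin, so $m_i^*=m_i$. Hence $\mu(u_r)\to\mu$, and Claim 3 is proved.

\smallskip
Let $\mu\mapsto u_\mu$ be the inverse map. By the claims it is a homeomorphism and an order isomorphism. Property 1), with a universal bound, is the first estimate in \eqref{rate}.

For 2), translate to the point $(x_k,t_k)$ where $Z_\mu=0$. The measure \eqref{cov} is then a probability measure with barycenter $-\nabla Z_\mu(x_k)$. If $|\nabla Z_\mu(x_k)|\to1$, each of its limits is a unit mass at some point $\xi$, and the corresponding fronts converge to $g(ct-\xi\cdot x)$. By monotonicity, the convergence at $x=0$ is uniform in $t$.

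Finally, let $u$, $v$ be two fronts which satisfy 1) and 2) with the same $\mu$. Then $h_u-h_v$ is bounded, and Lemma \ref{slide} b) applies. By 1), the translated measures \eqref{cov} converge, along a subsequence, to some $\mu_\infty\in\mathcal M$. Property 2) amounts to a bound by a modulus of $1-|\nabla Z_\mu|$. So it passes to the limit, and it holds for both $u_\infty$ and $v_\infty$ with the measure $\mu_\infty$. For $\xi\in\supp\mu_\infty$ we have $|\nabla Z_{\mu_\infty}(-r\xi)|\to1$ as $r\to\infty$. Since $u_\infty^{\tau^*}=v_\infty$, this forces $\tau^*=0$. Thus $u\ge v$, and by symmetry $u=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
By property 1), locally uniformly as $R\to\infty$,
\be\label{blow}
\frac{ch(Rx)}R\to\min_{\xi\in\supp\mu}\xi\cdot x.
\ee
The limit is linear only if $\supp\mu$ is one point, and then $u_\mu$ is planar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trav}]
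By \eqref{cov}, $u_\mu$ is invariant under the translations $(c'te_n,t)$ if and only if $c'\xi_n=c$ on $\supp\mu$. Up to a constant factor, there is only one such measure which is invariant under the orthogonal transformations of $x'$. The factor corresponds to a time shift. If $n=2$ and $c'>c$, there are two admissible directions. By \eqref{cov}, translations act transitively on the pairs of positive masses at these two points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trans}]
We recall the definition from \cite{BH}, \cite{H}. At each time, $\R^n$ is divided into two open sets $\Omega_t^\pm$ by their common boundary $\Gamma_t$, which is contained in a bounded number of graphs. Both sets contain balls of any given radius within bounded distance of each point of $\Gamma_t$. Finally, $u$ tends to $1$ in $\Omega^+_t$ and to $0$ in $\Omega_t^-$ as the distance to $\Gamma_t$ tends to infinity. All of this is uniform in $t$.

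If $\xi\cdot e\ge\eps>0$ on $\supp\mu$, then $\eps\le-\p_eZ_\mu\le|\nabla Z_\mu|\le1$. The sets $\Gamma_t=\{Z_\mu(\cdot,t)=0\}$ are uniformly Lipschitz graphs, and the distance to $\Gamma_t$ is comparable to $|Z_\mu|$. By 1) and \eqref{tail}, $u_\mu$ is a transition front.

Conversely, a transition front satisfies Definition \ref{front}, so it equals some $u_\mu$. By the compactness in Proposition \ref{mono}, $u(y,h(y)-1)$ is bounded below by a positive constant. Hence there is $r$ such that each $x$ has a point $y\in B_r(x)$ with $h(y)\ge h(x)+1$. Iterating, we find points $x_k$ with $|x_k|\le kr$ and $h(x_k)\ge h(0)+k$. So the limit in \eqref{blow} is positive at some point, and $\supp\mu$ lies in an open hemisphere.
\end{proof}

\end{document}
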